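# Steady rise of a gas bubble at large Reynolds number: the drag laws of Levich and Moore

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct steady solutions of the free surface Navier–Stokes equations that describe a gas bubble rising in an unbounded liquid. They exist for all large Reynolds numbers and all Weber numbers below a fixed threshold. The flow does not separate, and it converges to the potential flow as the viscosity vanishes. We prove that the drag obeys the law predicted by Levich in 1949, together with the correction computed by Moore in 1963:
$$C_D\simeq \frac{48}{\mathrm{Re}}\Big(1-\frac{2.211}{\sqrt{\mathrm{Re}}}\Big).$$
The spherical model of Burtea and Gérard-Varet is covered as the case of zero Weber number. More generally, every strictly convex, nondegenerate, axisymmetric inviscid bubble is a limit of viscous ones.

## 1. Bubbles in a slightly viscous liquid

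A millimetric air bubble in clean water rises at a Reynolds number of several hundreds. A solid sphere in this regime carries a large recirculating wake. The bubble does not: the liquid slips along its surface, and the flow stays close to the irrotational one [17]. This observation underlies the many models of bubbly liquids in which bubbles interact through a potential flow [25, 27]. By d'Alembert's paradox, however, a potential flow exerts no force on a body in uniform motion. The speed of rise is therefore fixed by a viscous correction, which one would like to deduce from the Navier–Stokes equations.

We address this question for the two models discussed by Burtea and Gérard-Varet in [4], with gravity added. We work in the frame of the bubble $B$, and set $S=\partial B$, $\Omega=\mathbb R^3\setminus\overline B$. Units are chosen so that the density of the liquid and the speed of rise are $1$, and $|B|=4\pi/3$. Gravity is $ge_z$, and $p$ is the pressure minus its hydrostatic part $gz$. Let $\mathrm T=2\nu D(u)-p\,\mathrm{Id}$, and let $\mathfrak n$ be the normal pointing out of $B$. A steady flow satisfies
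$$
\begin{aligned}
&u\cdot\nabla u+\nabla p-\nu\Delta u=0,\quad \operatorname{div}u=0 &&\text{in }\Omega,\\
&u\cdot\mathfrak n=0,\quad \mathrm T\mathfrak n\times\mathfrak n=0&&\text{on }S,\\
&u\to e_z&&\text{at infinity}.
\end{aligned}\tag{1.1}
$$
In the *free surface model*, the shape is determined by
$$\mathrm T\mathfrak n\cdot\mathfrak n-gz=-p_B+\sigma H\quad\text{on }S.\tag{1.2}$$
Here $p_B$ is the homogeneous gas pressure, $\sigma>0$ is the surface tension, and $H$ is the sum of the principal curvatures. In the *relaxed model* of [4], $B$ is the unit ball and only two moments of the normal stress are prescribed:
$$\frac1{4\pi}\int_S\mathrm T\mathfrak n\cdot\mathfrak n=-p_B,\qquad \int_S\mathrm T\mathfrak n=g|B|e_z.\tag{1.3}$$
As the speed and the volume are given, $g$ and $p_B$ are among the unknowns. Any gas law $p_B=c|B|^{-\gamma}$ is met by adding a constant to $p$. As usual, the slow expansion of the bubble with altitude is neglected.

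In both models the drag balances the buoyancy:
$$\mathcal F:=\int_S\mathrm T\mathfrak n\cdot e_z=g|B|.$$
The Reynolds number, Weber number and drag coefficient are
$$\mathrm{Re}=2/\nu,\qquad \mathrm{We}=2/\sigma,\qquad C_D=2\mathcal F/\pi .$$

Levich [16] proposed to equate $\mathcal F$ with the energy that viscosity would dissipate in the potential flow. For a sphere this gives $\mathcal F=12\pi\nu$, that is $C_D=48/\mathrm{Re}$. Moore obtained the next term by matching a boundary layer with a wake [20], and then treated deformed bubbles [21]. These formulas are in constant use, but their derivations are formal. They take for granted that a solution close to the potential flow exists. They also rest on approximations that break down at the rear stagnation point.

On the mathematical side, Leray solutions of the unsteady relaxed model were built in [4]; see [15] for a related compressible model and [5] for the inviscid counterpart. The inviscid limit with slip or free surface conditions is understood on bounded time intervals [14, 18], which gives no information on steady states. Steady boundary layers have been justified near flat walls [9, 13], but these results do not cover the flow round a body with its stagnation points and wake. Past a fixed obstacle, Leray's method gives steady solutions for every $\nu$, with bounds that degenerate as $\nu\to0$ [8]. Steady drops with a free surface were constructed in [2, 7, 26], under smallness assumptions that keep the Reynolds number small. For inviscid steady bubbles we refer to [19]. As far as we know, no solution of (1.1)–(1.2) was available at large Reynolds number, and Levich's law had not been proved for steady solutions of either model.

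The purpose of this paper is to construct such solutions and to prove the two drag laws. The results are stated in Section 2, and the method is described in Section 3.

## 2. Statement of the main results

### 2.1 Inviscid bubbles

We write $r$ for the distance to the $z$ axis. All objects are axisymmetric, and all flows are without swirl. Shapes are described by axisymmetric functions $h\in C^{2,1/2}(\mathbb S^2)$, $h>-1$, through
$$B_h=\{|x|<1+h(x/|x|)\}.$$
Functions on $\partial B_h$ are identified with functions on $\mathbb S^2$. We denote by $\kappa$ the curvature of the meridian of $\partial B_h$, and say that $B_h$ is *strictly convex* if $\kappa>0$.

Let $u^h$ be the potential flow outside $B_h$, tangent to the boundary and equal to $e_z$ at infinity. Its dissipation per unit viscosity is
$$\mathcal D(h):=2\int_{\Omega}|D(u^h)|^2,\qquad \mathcal D(0)=12\pi .$$

We set $\varepsilon=1/\sigma=\mathrm{We}/2$, and agree that $\varepsilon=0$ stands for the relaxed model. For $\lambda,\mu\in\mathbb R$, let
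$$\mathcal M_\varepsilon(h,\lambda,\mu):=\Big(H-\frac\varepsilon2|u^h|^2-\lambda+\mu z,\quad |B_h|-\frac{4\pi}3,\quad \int_{B_h}z\Big).$$
By the classical smooth dependence of harmonic functions on the domain, this is a smooth map from an open subset of $C^{2,1/2}\times\mathbb R^2$ to $C^{1/2}\times\mathbb R^2$. At a zero of $\mathcal M_\varepsilon$, integration against $\mathfrak n_z$ and d'Alembert's paradox give $\mu=0$.

**Definition 2.1.** An *inviscid bubble* is a pair $(\varepsilon_*,h_*)$, $\varepsilon_*\ge0$, such that $\mathcal M_{\varepsilon_*}(h_*,\lambda_*,0)=0$ for some $\lambda_*$. It is *nondegenerate* if the differential of $\mathcal M_{\varepsilon_*}$ at this point is invertible.

A nondegenerate inviscid bubble lies on a local branch $(\varepsilon,h_\varepsilon)$ of inviscid bubbles.

The sphere $(0,0)$ is nondegenerate. Indeed, the differential is then
$$(h,\lambda,\mu)\mapsto\Big(-(\Delta_{\mathbb S^2}+2)h-\lambda+\mu z,\ \int_{\mathbb S^2} h,\ \int_{\mathbb S^2} hz\Big),$$
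and the axisymmetric kernel of $\Delta_{\mathbb S^2}+2$ is spanned by $z$.

### 2.2 Existence and drag

By a *steady rising bubble* we mean a solution of (1.1)–(1.2) if $\varepsilon>0$, or of (1.1) and (1.3) if $\varepsilon=0$. We require that $B=B_h$, that $u,p$ be smooth in $\Omega$, and that
$$u\in C^{1,1/2}_{loc}(\overline\Omega),\qquad p\in C^{1/2}_{loc}(\overline\Omega),\qquad \nabla u\in L^2(\Omega).$$

**Theorem 2.2 (existence and Levich's law).** *Let $(\varepsilon_*,h_*)$ be the sphere $(0,0)$, or any strictly convex nondegenerate inviscid bubble with $\varepsilon_*>0$. There exist $\varepsilon_0,\nu_0,C>0$ with the following property. For all $\varepsilon\ge0$ with $|\varepsilon-\varepsilon_*|\le\varepsilon_0$, and all $0<\nu\le\nu_0$, there is a steady rising bubble such that:*

*i) it is close to the inviscid one:*
$$\|h-h_\varepsilon\|_{C^{2,1/2}}\le C\varepsilon\nu^{1/20},\qquad \|u-u^h\|_{L^\infty}\le C\nu^{1/20},\qquad\|\nabla(u-u^h)\|_{L^2}\le C\nu^{1/4};$$

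*ii) the flow does not separate: $u_z>0$ on $\overline\Omega$, except at the two poles of $S$;*

*iii) the drag satisfies*
$$|\mathcal F-\nu\mathcal D(h)|\le C\nu^{3/2}.$$

*In particular, $\mathcal F/\nu\to\mathcal D(h_\varepsilon)$ as $\nu\to0$.*

**Theorem 2.3 (Moore's law).** *Take $(\varepsilon_*,h_*)=(0,0)$ in Theorem 2.2. As $\mathrm{Re}\to\infty$ and $\mathrm{We}\to0$, the value $\mathrm{We}=0$ being allowed,*
$$C_D=\frac{48}{\mathrm{Re}}\Big(1-\frac{c_M}{\sqrt{\mathrm{Re}}}+o(\mathrm{Re}^{-1/2})+O(\mathrm{We})\Big),$$
*where*
$$c_M=\frac{4\sqrt2}{5\sqrt\pi}\big(6\sqrt3+5\sqrt2-14\big)=2.2107\ldots$$

**Remark 2.4.** The thresholds $\varepsilon_0$ and $\nu_0$ are independent of each other. Near the sphere, the solutions deviate from sphericity by $O(\mathrm{We})$, uniformly in the Reynolds number. Their drag coincides with that of the relaxed model of [4], up to a relative error $O(\mathrm{We})+o(\mathrm{Re}^{-1/2})$.

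**Remark 2.5.** We check convexity and nondegeneracy only for small Weber numbers. For larger ones, they are hypotheses on the inviscid problem alone. We make no claim about uniqueness or stability, and the exponent $1/20$ is not optimized.

## 3. Strategy of proof

### 3.1 Stream function and vorticity

For an axisymmetric function $\Psi$, set
$$\mathcal U[\Psi]:=\operatorname{curl}(r\Psi e_\vartheta)=-r\partial_z\Psi\,e_r+(2\Psi+r\partial_r\Psi)e_z,$$
where $e_\vartheta$ is the azimuthal unit vector. The field $u=\mathcal U[\Psi]$ has Stokes stream function $\psi=r^2\Psi$:
$$\partial_r\psi=ru_z,\qquad\partial_z\psi=-ru_r,\qquad u\cdot\nabla\psi=0.$$
Its vorticity is $-r\zeta e_\vartheta$, where
$$\zeta=\Delta_5\Psi,\qquad \Delta_5:=\partial_r^2+\tfrac3r\partial_r+\partial_z^2 .$$
The operator $\Delta_5$ is the Laplacian on axisymmetric functions of $\mathbb R^5$. We denote by $\widehat\Omega,\widehat S\subset\mathbb R^5$ the sets with the same meridian sections as $\Omega,S$. They are of class $C^{2,1/2}$, and their measures are $\pi r^2$ times those of $\Omega$ and $S$.

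The momentum equation reads
$$\nabla\big(p+\tfrac12|u|^2\big)=\zeta\nabla\psi+\nu\,\mathcal U[\zeta].\tag{3.1}$$
For any axisymmetric $\zeta$, the curl of the right-hand side is $r(L\zeta)e_\vartheta$, where
$$L:=u\cdot\nabla-\nu\Delta_5 .$$

If $\Psi=0$ on $S$, then $u=r\,\partial_{\mathfrak n}\Psi\,\mathfrak t$ on $S$, with $\mathfrak t=-\mathfrak n_ze_r+\mathfrak n_re_z$. From $\partial_{\mathfrak t}u\cdot\mathfrak n=-\kappa\, u\cdot\mathfrak t$ we get
$$2D(u)\mathfrak n\cdot\mathfrak t=r\big(\zeta-2\kappa\,\partial_{\mathfrak n}\Psi\big).$$
We are thus led to the system
$$
\begin{aligned}
\Delta_5\Psi&=\zeta\ \text{ in }\widehat\Omega,&\Psi&=0\ \text{ on }\widehat S,&\Psi&\to\tfrac12\ \text{ at infinity},\\
L\zeta&=0\ \text{ in }\widehat\Omega,&\zeta&=2\kappa\,\partial_{\mathfrak n}\Psi\ \text{ on }\widehat S,&\zeta&\to0\ \text{ at infinity}.
\end{aligned}\tag{3.2}
$$
The potential flow is $u^h=\mathcal U[\Psi^h]$, where $\Psi^h$ solves the first line with $\zeta=0$. For the sphere, $\Psi^0=\frac12(1-|x|^{-3})$, and the corresponding boundary value of $\zeta$ is $3$.

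The maximum principle for $\zeta$ goes back to [28], and the five-dimensional point of view is classical [22]. The slip condition was used as a Dirichlet condition on the vorticity in [6].

### 3.2 A global barrier

The maximum principle bounds $\zeta$ independently of $\nu$. The difficulty is to show that $\zeta$ is confined to a thin layer and a thin wake, so that it barely perturbs the flow that carries it.

We do not match asymptotic expansions. We compare $\zeta$ with a single function of $z$ and of the *exact* stream function $\psi$. The use of $\psi$ as a coordinate is borrowed from the von Mises transformation of Prandtl's theory [24]. Since $u\cdot\nabla\psi=0$, transport across the layer disappears, including near the rear stagnation point.

For a constant $K\ge1$ to be fixed, let
$$\delta=K\sqrt\nu,\qquad\theta(z)=\frac{e^z}{1+e^z},\qquad s(z)=\delta+96\,\nu\log(1+e^z).$$
The barrier is
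$$f(z,\psi):=\theta(z)\Big(\frac\delta{s(z)}\Big)^{8/5}\Big(1+\frac\psi{s(z)}\Big)^{-40}.\tag{3.3}$$

Section 4 shows that a vorticity dominated by $f$ induces a small velocity. Section 5 shows conversely that, if the velocity is close to the potential flow, then $\zeta\lesssim f$. A fixed point argument on the shape and the vorticity gives Theorem 2.2 in Section 6. In Section 7 we identify the limits of $\zeta$ in the layer and in the wake by compactness, and deduce Theorem 2.3.

## 4. Preliminaries

We fix a small $\rho_0>0$, and let $\mathcal H$ be the closed ball of center $h_*$ and radius $\rho_0$ in $C^{2,1/2}$. By the inverse function theorem, $\rho_0,\varepsilon_0,c>0$ can be chosen so that the following holds.

**(I)** For $|\varepsilon-\varepsilon_*|\le\varepsilon_0$ and $\|F\|_{C^{1/2}}\le c$, the equation $\mathcal M_\varepsilon(h,\lambda,\mu)=(F,0,0)$ has a unique solution in the closed ball of center $(h_*,\lambda_*,0)$ and radius $\rho_0$, for the maximum of the three norms. It depends in a Lipschitz way on $(F,\varepsilon)$.

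If $\varepsilon_*>0$, we take $\varepsilon_0<\varepsilon_*$. The constants in the symbols $\lesssim$ and $\simeq$ are independent of $\nu$, $\varepsilon$ and $h\in\mathcal H$. For $\rho_0$ small we have $\kappa\simeq1$, hence $\mathfrak n_r\simeq r$ on $S$.

Let $\mathbb B_R$ be the ball of radius $R$ centered at the origin. We fix $R\ge4$ with $B_h\subset\mathbb B_{R/4}$ for all $h\in\mathcal H$, and set
$$d:=\min(1,\operatorname{dist}(x,S)),\qquad \|\phi\|_*:=\|\phi\|_{C^{1,1/2}(\overline\Omega\cap\mathbb B_R)}+\sup_\Omega\big(|\phi|+(1+r)|\nabla\phi|\big).$$

### 4.1 Flows close to the potential flow

**Lemma 4.1.** *There exist $\eta,R_1>0$ with the following property. Let $h\in\mathcal H$, and let $\Psi=\Psi^h-\phi$ with $\phi=0$ on $S$ and $\|\phi\|_*\le\eta$. Then $u=\mathcal U[\Psi]$ and $\psi=r^2\Psi$ satisfy $\partial_{\mathfrak n}\Psi\simeq1$ on $S$, and*
$$\psi\simeq r^2d,\qquad u_z\simeq\min(1,d+r^2),\qquad |u|^2\lesssim u_z\quad\text{in }\Omega,\tag{4.1}$$
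$$|\nabla\psi|^2\le\tfrac{11}5\,\psi\,u_z\quad\text{for }|x|\ge R_1.\tag{4.2}$$

*Proof.* Schauder estimates and Hopf's lemma show that $\Psi^h$ is bounded in $C^{2,1/2}$, that $\Psi^h\simeq d$, and that $\partial_{\mathfrak n}\Psi^h\simeq1$ on $S$. At infinity,
$$|\Psi^h-\tfrac12|+|x||\nabla\Psi^h|\lesssim|x|^{-3}.$$
Since $|\phi|\le\eta d$, we get $\Psi\simeq d$ and $\partial_{\mathfrak n}\Psi\simeq1$ for $\eta$ small.

Let $x$ be close to $S$, and let $x_S$ be its projection on $S$. Then $\mathfrak n_r(x_S)\simeq r(x)$, and
$$u_z(x)=2\Psi(x)+r\,\mathfrak n_r\,\partial_{\mathfrak n}\Psi(x_S)+O\big(r(d+\eta d^{1/2})\big).$$
The sum of the first two terms is $\simeq d+r^2$. The remainder is $O\big((d^{1/2}+\eta)(d+r^2)\big)$. Hence $u_z\simeq d+r^2$ for $d\le d_0$, if $d_0$ and $\eta$ are small.

This applies in particular to $u^h_z$, which is harmonic in $\Omega$ and tends to $1$ at infinity. By the minimum principle, $u_z^h\gtrsim d_0$ where $d\ge d_0$. As $|u-u^h|\le3\eta$, the estimate of $u_z$ follows after reducing $\eta$. Next, $u_r^2=r^2(\partial_z\Psi)^2\lesssim\min(1,r^2)\lesssim u_z$, which completes (4.1).

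Finally, $|\nabla\psi|^2/(\psi u_z)=|u|^2/(\Psi u_z)=2+O(\eta+|x|^{-3})$ for large $|x|$. This gives (4.2). ∎

We call such a function $\Psi$ *admissible*. From (4.1) and $|\nabla\psi|=r|u|$ we deduce
$$\frac{r^2}{u_z}\lesssim \mathbf 1_{|z|\le R}+\psi,\qquad|\nabla\psi|^2\lesssim u_z^2(1+\psi),\qquad\min(1,\psi)\lesssim u_z^2.\tag{4.3}$$
Moreover, $\partial_r\psi=ru_z>0$ off the axis. Therefore $(z,\psi)\in\mathbb R\times(0,\infty)$ are global coordinates on the meridian section of $\Omega$. For axisymmetric integrands,
$$dx=\frac{2\pi}{u_z}\,d\psi\,dz.\tag{4.4}$$

### 4.2 The velocity induced by a layer and a wake

**Lemma 4.2.** *Fix $K$ and $A$. Let $h\in\mathcal H$, let $\nu$ be small, and let $\zeta$ be Hölder continuous with $0\le\zeta\le Af(z,r^2d)$. There is a unique solution of*
$$-\Delta_5\phi=\zeta\ \text{ in }\widehat\Omega,\qquad \phi=0\ \text{ on }\widehat S,\qquad\phi\to0\ \text{ at infinity}.$$
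*It is nonnegative, and $r\nabla\phi\to0$ at infinity. With constants depending on $K$ and $A$,*
$$\int_{\Omega\cap\mathbb B_{2R}}r^2\zeta\lesssim\sqrt\nu,\qquad\|\phi\|_*\lesssim\nu^{1/20},\qquad\int_Sr^2(\partial_{\mathfrak n}\phi)^2\lesssim\nu^{3/5}.\tag{4.5}$$

*Proof.* On $\mathbb B_{2R}$ we have $s\simeq\delta$. Applying (4.1), (4.3) and (4.4) to the potential flow, we bound the first integral in (4.5) by
$$C\int_0^\infty(1+\psi/\delta)^{-40}\,d\psi\lesssim\sqrt\nu .$$
Since $\zeta$ is bounded, it follows that
$$\|\zeta\|_{L^q(\widehat\Omega\cap\mathbb B_{2R})}\lesssim\nu^{1/(2q)},\qquad 1\le q<\infty.\tag{4.6}$$

Let $V_1$ and $V_2$ be the Newtonian potentials in $\mathbb R^5$ of $\zeta\mathbf 1_{|x|<R}$ and $\zeta\mathbf 1_{|x|\ge R}$. By (4.6) with $q=10$,
$$|V_1|+(1+|x|)|\nabla V_1|\lesssim\nu^{1/20}(1+|x|)^{-3}.$$

For $|x|\ge R$ we have $d=1$, so that $\zeta\lesssim(1+r^2/\delta)^{-8/5}$. This majorant does not depend on $z$. Integrating the kernels $|x|^{-3}$ and $|x|^{-4}$ in $z$ leaves the kernels $r^{-2}$ and $r^{-3}$ of $\mathbb R^4$. Since $2<\frac{16}5<4$, we obtain
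$$V_2\lesssim\delta\,(1+r/\sqrt\delta)^{-6/5},\qquad|\nabla V_2|\lesssim\sqrt\delta\,(1+r/\sqrt\delta)^{-11/5}.$$
For fixed $\nu$, $\zeta$ tends to $0$ as $|z|\to\infty$. By dominated convergence, $V_2$ and $r\nabla V_2$ therefore tend to $0$ at infinity.

Set $\phi=V_1+V_2-V_3$, where $V_3$ is the decaying harmonic function equal to $V_1+V_2$ on $\widehat S$. The maximum principle gives uniqueness, as well as
$$0\le\phi\le V_1+V_2,\qquad 0\le V_3\lesssim\nu^{1/20}|x|^{-3}.$$
Hence $|\nabla V_3|\lesssim\nu^{1/20}|x|^{-4}$ for $|x|\ge R$.

Local $W^{2,q}$ estimates up to the boundary [11, Chapter 9] and (4.6) give, for $1<q<\infty$,
$$\|\phi\|_{W^{2,q}(\widehat\Omega\cap\mathbb B_R)}\lesssim\|\zeta\|_{L^q(\widehat\Omega\cap\mathbb B_{2R})}+\|V_1+V_2\|_{L^q(\mathbb B_{2R})}\lesssim\nu^{1/(2q)}.$$
In dimension five, $W^{2,10}$ embeds in $C^{1,1/2}$, and functions of $W^{1,5/3}$ have traces in $L^2$. The choices $q=10$ and $q=5/3$ complete the proof of (4.5). ∎

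## 5. Auxiliary problem with prescribed flow

In this section $h\in\mathcal H$, and $\Psi$ is admissible. We assume in addition that $\Psi\in C^{2,1/2}_{loc}(\overline\Omega)$ and $\Delta_5\Psi\ge0$.

### 5.1 Confinement of the vorticity

**Proposition 5.1.** *One can choose $K$ so that, for $\nu$ small enough, the problem*
$$L\tilde\zeta=0\ \text{ in }\widehat\Omega,\qquad\tilde\zeta=2\kappa\,\partial_{\mathfrak n}\Psi\ \text{ on }\widehat S,\qquad\tilde\zeta\to0\ \text{ at infinity}$$
*has a unique solution. It is axisymmetric, and*
$$0\le\tilde\zeta\lesssim f(z,\psi),\qquad\|\tilde\zeta\|_{C^{1/2}(\overline\Omega)}\lesssim\nu^{-1/2}.\tag{5.1}$$
*The number $K$, the threshold on $\nu$ and the constants in (5.1) depend only on $\mathcal H$ and $\eta$.*

*Proof. Step 1: $f(z,\psi)$ is a supersolution on the set $\{u_z\ge\sqrt\nu\}$.* In this step the constants do not depend on $K$, and $\delta\le1$. Set
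$$\xi=\psi/s,\qquad m=1-\theta+\nu/s .$$
Since $\theta'=\theta(1-\theta)$ and $s'=96\nu\theta$, the partial derivatives of $f$ satisfy
$$\frac{f_z}f=1-\theta+\frac{96\nu\theta}s\Big(\frac{192}5-\frac{40}{1+\xi}\Big),\qquad\frac{f_\psi}f=-\frac{40}{s+\psi},\qquad\frac{f_{\psi\psi}}f=\frac{1640}{(s+\psi)^2},$$
$$|f_{zz}|\lesssim mf,\qquad|f_{z\psi}|\lesssim\frac{mf}{s+\psi}.$$
As $u\cdot\nabla\psi=0$,
$$L[f(z,\psi)]=u_zf_z-\nu\big(f_{\psi\psi}|\nabla\psi|^2+f_\psi\Delta_5\psi+2f_{z\psi}\partial_z\psi+f_{zz}\big).$$
A direct computation gives
$$\Delta_5\psi=4u_z+r^2\Delta_5\Psi\ge4u_z .$$
By (4.3) and the inequality $1+\psi\le(s+\psi)/\delta$, we have $\nu|f_{z\psi}\partial_z\psi|\lesssim\sqrt\nu\,m\,u_zf$. The same bound holds for $\nu|f_{zz}|$, because $u_z\ge\sqrt\nu$. Therefore
$$
\begin{aligned}
\frac{L[f]}{u_zf}\ge{}&1-\theta+\frac\nu s\Big[96\,\theta\Big(\frac{192}5-\frac{40}{1+\xi}\Big)+\frac{160}{1+\xi}\Big]\\
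&-\frac{1640\,\nu|\nabla\psi|^2}{u_z(s+\psi)^2}-C\sqrt\nu\,m .
\end{aligned}\tag{5.2}
$$

Suppose first that $z\le R_1$. Then $1-\theta\ge c_0:=1-\theta(R_1)>0$. The term with the bracket is $O(\sqrt\nu)$. By (4.3),
$$\frac{\nu|\nabla\psi|^2}{u_z(s+\psi)^2}\lesssim\frac{\nu(1+\psi)}{(\delta+\psi)^2}\le\frac\nu{\delta^2}=\frac1{K^2}.$$
The right-hand side of (5.2) is thus at least $c_0-CK^{-2}-C\sqrt\nu$. We fix $K$ large, so that this is positive for small $\nu$.

Suppose now that $z\ge R_1$. Replacing $\theta$ by $1$ in the bracket costs $O((1-\theta)\nu/s)=O(\sqrt\nu\,m)$. By (4.2),
$$\frac{L[f]}{u_zf}\ge1-\theta+\frac\nu sQ(\xi)-C\sqrt\nu\,m,$$
where
$$Q(\xi)=\frac{18432}5-\frac{3680}{1+\xi}-\frac{3608\,\xi}{(1+\xi)^2}=\frac{32+424\,\xi+18432\,\xi^2}{5(1+\xi)^2}\ge1 .$$
Hence $L[f]\ge(1-C\sqrt\nu)\,m\,u_zf>0$.

*Step 2: comparison.* The boundary data lie between $0$ and a constant $M$. Let $\zeta_j$ solve the equation in $\widehat\Omega\cap\mathbb B_j$, with these data on $\widehat S$ and zero data on $\partial\mathbb B_j$. The drift of $L$ is bounded and locally Hölder continuous in $\mathbb R^5$. So $\zeta_j$ exists, is axisymmetric, increases with $j$, and satisfies $0\le\zeta_j\le M$.

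On $S\cup\{u_z\le\sqrt\nu\}$, the coordinate $z$ is bounded and $\psi\lesssim\nu$, by (4.1) and (4.3). Hence $Cf\ge M$ on this set for some $C$. On its complement, Step 1 and the maximum principle give $\zeta_j\le Cf$.

Since $f(z,\psi)\to0$ at infinity, $\tilde\zeta=\lim\zeta_j$ is a solution. It is unique by the maximum principle.

*Step 3: Hölder bound.* The function $\tilde\zeta(\nu x)$ is bounded, and solves an equation with unit diffusion and bounded drift. Its domain is uniformly of class $C^{2,1/2}$. Its boundary data, and its drift near the boundary, are bounded in $C^{1/2}$. Interior gradient estimates and the boundary estimates of [10] bound it in $C^{1/2}$, uniformly in $\nu$. Scaling back gives the second part of (5.1). ∎

### 5.2 The normal stress

The field $\tilde\zeta\nabla\psi+\nu\,\mathcal U[\tilde\zeta]$ is curl free, and $\Omega$ is simply connected. So there is a function $b$ with
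$$\nabla b=\tilde\zeta\nabla\psi+\nu\operatorname{curl}(r\tilde\zeta e_\vartheta).\tag{5.3}$$

**Lemma 5.2.** *The function $b$ is of class $C^{1/2}$ up to $S$. If it is normalized by $\int_Sb=0$, its $C^{1/2}$ norm in a fixed neighborhood of $S$ is $O(\nu^{1/12})$.*

*Proof.* Let $O$ be a ball of small radius $\rho$ contained in $\Omega\cap\mathbb B_R$, or the intersection of $\Omega$ with such a ball centered on $S$. These sets are uniformly Lipschitz after rescaling. Denote by $b_O$ the mean of $b$ on $O$. Nečas' inequality $\|b-b_O\|_{L^2(O)}\le C\|\nabla b\|_{H^{-1}(O)}$ holds with a scale invariant constant [3, Chapter IV].

In (5.3) we may subtract a constant under the curl. This yields
$$\|b-b_O\|_{L^2(O)}\lesssim\rho^2\Big(\|\tilde\zeta\nabla\psi\|_{L^6(O)}+\nu\|r\tilde\zeta e_\vartheta\|_{C^{1/2}(O)}\Big).$$
Since $|\nabla\psi|\lesssim r$, the first estimate in (4.5) bounds the first norm by $C\nu^{1/12}$. By (5.1), the second term is $O(\nu^{1/2})$. We conclude by Campanato's characterization of $C^{1/2}$. ∎

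## 6. Construction of the solution and Levich's law

### 6.1 The fixed point

Let $\Omega_*$ be the exterior of $B_{h_*}$, and let $d_*$ be the corresponding function $d$. Choose a smooth radial cut-off $\chi$, equal to $1$ on $\mathbb B_{R/4}$ and supported in $\mathbb B_{R/2}$. For $\rho_0$ small, the map
$$\Theta_h(x)=\Big(1+\chi(x)\,\frac{h-h_*}{1+h_*}\big(x/|x|\big)\Big)x$$
is a diffeomorphism from $\overline{\Omega_*}$ to $\overline\Omega$. It changes $r$ and $d$ by bounded factors, and $z$ by a bounded amount. Hence, for every admissible $\Psi$,
$$f(z,\psi)\circ\Theta_h\simeq f(z,r^2d)\circ\Theta_h\simeq f_*:=f(z,r^2d_*).$$
We can therefore fix a constant $A_1$, depending only on $\mathcal H$ and $\eta$, such that the solution of Proposition 5.1 always satisfies
$$\tilde\zeta\circ\Theta_h\in\mathcal Z:=\big\{\zeta_*\text{ axisymmetric}:\ 0\le\zeta_*\le A_1f_*,\ \ \|\zeta_*\|_{C^{1/2}}\le A_1\nu^{-1/2}\big\}.$$
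For fixed $\nu$, $f_*$ tends to $0$ at infinity. So $\mathcal H\times\mathcal Z$ is convex and compact in $C^2(\mathbb S^2)\times L^\infty(\Omega_*)$.

Given $(h,\zeta_*)\in\mathcal H\times\mathcal Z$, we perform three operations.

1. We set $\zeta=\zeta_*\circ\Theta_h^{-1}$, and $\Psi=\Psi^h-\phi$ with $\phi$ given by Lemma 4.2. For $\nu$ small, $\|\phi\|_*\le C\nu^{1/20}\le\eta$. Thus $\Psi$ is admissible, and $\Delta_5\Psi=\zeta\ge0$. By Schauder estimates, $u=\mathcal U[\Psi]$ satisfies $\|\nabla u\|_{C^{1/2}}\lesssim\nu^{-1/2}$ near $S$.

2. We let $\tilde\zeta$ and $b$ be as in Section 5, and define on $S$
$$N:=-b+\tfrac12|u|^2+2\nu D(u)\mathfrak n\cdot\mathfrak n .$$
By the previous bounds and Lemma 5.2,
$$\big\|N-\tfrac12|u^h|^2\big\|_{C^{1/2}(S)}\lesssim\nu^{1/20}.\tag{6.1}$$

3. For $\nu$ small, (I) provides $\tilde h\in\mathcal H$ and $\lambda,\mu$ such that
$$\mathcal M_\varepsilon(\tilde h,\lambda,\mu)=\big(\varepsilon(N-\tfrac12|u^h|^2),\,0,\,0\big).\tag{6.2}$$

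The map $(h,\zeta_*)\mapsto(\tilde h,\tilde\zeta\circ\Theta_h)$ sends $\mathcal H\times\mathcal Z$ to itself.

It is also continuous. Take a convergent sequence in $\mathcal H\times\mathcal Z$. After composition with $\Theta_h$, the functions $\phi,\tilde\zeta,b,N,\tilde h$ are locally bounded in their respective Hölder spaces, and $\phi,\tilde\zeta$ decay uniformly at infinity. Any limit of a subsequence solves the limiting problems, each of which has a unique solution. So the whole sequence of images converges.

Schauder's theorem gives a fixed point, for which $\tilde h=h$ and $\tilde\zeta=\zeta$. Then $(\Psi,\zeta)$ solves (3.2), and is smooth in $\widehat\Omega$ by elliptic regularity. Set $p=b-\frac12|u|^2$. By (3.1) and Lemma 4.2, $(u,p)$ solves (1.1), and $N=\mathrm T\mathfrak n\cdot\mathfrak n$.

- If $\varepsilon>0$, equation (6.2) reads $H=\lambda+\varepsilon N-\mu z$. This is (1.2), with $g=\mu/\varepsilon$ and $p_B=\lambda/\varepsilon$. Integration against $\mathfrak n_z$ gives $\mathcal F=g|B|$.
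- If $\varepsilon=0$, then $h=0$. The horizontal force vanishes by symmetry, and (1.3) defines $g$ and $p_B$.

The first two bounds of Theorem 2.2 i) follow from (I), (6.1) and (4.5). Assertion ii) follows from (4.1).

### 6.2 The drag

We first estimate two integrals of the vorticity. By (4.3), (4.4) and (5.1),
$$\int_\Omega r^2\zeta^2\lesssim\delta+\int_{\mathbb R}\theta^2\Big(\frac\delta s\Big)^{16/5}s^2\,dz\lesssim\delta+\frac{\delta^3}\nu\lesssim\sqrt\nu.\tag{6.3}$$

Next, $1-2\Psi^h$ is harmonic in $\widehat\Omega$, equal to $1$ on $\widehat S$, and $O(|x|^{-3})$. Green's formula in $\mathbb R^5$ and the bound $s\lesssim\delta(1+|z|)$ give
$$\int_Sr^2\partial_{\mathfrak n}\phi=\int_\Omega r^2\zeta\,(1-2\Psi^h)\lesssim\delta+\int_{\mathbb R}\frac{\delta^{8/5}s^{2/5}}{(1+|z|)^3}\,dz\lesssim\sqrt\nu.\tag{6.4}$$
Note that $\partial_{\mathfrak n}\phi\ge0$ on $S$, because $\phi\ge0$.

The field $v=u-e_z$ is divergence free and tends to $0$ at infinity. By (6.3), its curl is in $L^2$. Truncate $v$ near $B$, and compare it with the field of $\dot H^1(\mathbb R^3)$ that has the same divergence and curl. The difference is harmonic and vanishes by Liouville's theorem. Hence $\nabla v\in L^2$ and $v\in L^6$.

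We now use a theorem of Babenko [1]; see also [8, Section X.6]. It states that if a smooth steady Navier–Stokes flow outside a ball satisfies $\nabla u\in L^2$ and $u\to e_z$, then $u-e_z\in L^q$ for all $q>2$ and, up to a constant, $p\in L^q$ for all $q>3/2$.

Multiply the momentum equation by $v$ and by a cut-off at $|x|\simeq j$. The error is bounded by
$$\frac Cj\int_{j<|x|<2j}\big(|\nabla v|+|p|+|v|\big)|v|.$$
It tends to $0$ as $j\to\infty$, since $v,p\in L^3$ and $\nabla v\in L^2$. On $S$ we have $u\cdot\mathfrak n=0$ and $\mathrm T\mathfrak n\cdot u=0$. We obtain
$$\mathcal F=2\nu\int_\Omega|D(u)|^2 .$$

Now $2|D(u)|^2=|\operatorname{curl}u|^2+2\operatorname{div}(v\cdot\nabla v)$. On $S$, $(u\cdot\nabla u)\cdot\mathfrak n=-\kappa|u|^2$. The field $\partial_zu=\operatorname{curl}(u\times e_z)$ has no flux through $S$. Therefore
$$\frac{\mathcal F}\nu=\int_\Omega r^2\zeta^2+2\int_S\kappa\,r^2(\partial_{\mathfrak n}\Psi)^2.$$
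The same computation for $u^h$ gives
$$\mathcal D(h)=2\int_S\kappa\,r^2(\partial_{\mathfrak n}\Psi^h)^2.$$
In particular, $\mathcal D$ is Lipschitz near $h_*$. Subtracting the two formulas and using (4.5), we find
$$\frac{\mathcal F}\nu-\mathcal D(h)=\int_\Omega r^2\zeta^2-4\int_S\kappa\,\partial_{\mathfrak n}\Psi^h\;r^2\partial_{\mathfrak n}\phi+O(\nu^{3/5}).\tag{6.5}$$
Assertion iii) follows from (6.3) and (6.4).

Finally, $w=u-u^h$ is tangent to $S$. The same integration by parts yields
$$\int_\Omega|\nabla w|^2=\int_\Omega r^2\zeta^2+\int_S\kappa\,r^2(\partial_{\mathfrak n}\phi)^2\lesssim\sqrt\nu .$$
This completes the proof of Theorem 2.2. ∎

## 7. Moore's correction

Let $(\varepsilon_*,h_*)=(0,0)$, and consider any sequence $(\varepsilon,\nu)\to(0,0)$. Then $\|h\|_{C^{2,1/2}}\lesssim\varepsilon$, so that
$$\mathcal D(h)=12\pi+O(\varepsilon),\qquad\kappa\,\partial_{\mathfrak n}\Psi^h=\tfrac32+O(\varepsilon).$$
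Moreover, $u-u^0\to0$ uniformly in $\Omega$, and $\zeta\to3$ uniformly on $S$.

We use the coordinates $z$ and $Y=\psi/\sqrt\nu$. By (6.4), (6.5) and (4.4),
$$\frac{\mathcal F}\nu=\mathcal D(h)+\sqrt\nu\,\big(J+o(1)\big),\qquad J:=2\pi\iint\frac{r^2}{u_z}\Big(\zeta^2-6(1-2\Psi^h)\zeta\Big)\,dY\,dz.\tag{7.1}$$
It remains to find the limit of $J$. The two profiles obtained below are those of Moore [20].

### 7.1 The boundary layer

Let $\varphi(z,Y)$ be a smooth test function that vanishes on $S$ and is supported away from the axis. In the measure $dx$, the adjoint of $\Delta_5$ is $E^2=\partial_r^2-\frac1r\partial_r+\partial_z^2$, and $E^2\psi=r^2\zeta$. Testing $L\zeta=0$ with $\varphi$ gives
$$\iint\zeta\big(\varphi_z+a_\nu\varphi_{YY}+\mathcal R[\varphi]\big)\,dY\,dz=-\int\big(a_\nu\,\zeta\,\varphi_Y\big)\big|_{Y=0}\,dz,\tag{7.2}$$
where
$$a_\nu=\frac{r^2|u|^2}{u_z},\qquad\mathcal R[\varphi]=\frac{\sqrt\nu}{u_z}\big(r^2\zeta\varphi_Y+2\partial_z\psi\,\varphi_{zY}\big)+\frac\nu{u_z}\varphi_{zz}.$$

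For fixed $(z,Y)$, the corresponding point tends to the unit sphere if $|z|<1$, and to the axis if $|z|>1$. On the sphere, $u^0_z=\frac32r^2$ and $|u^0|=\frac32r$. Hence, almost everywhere and boundedly on bounded sets,
$$a_\nu\to a(z):=\tfrac32(1-z^2)_+,\qquad\frac{r^2}{u_z}\to\tfrac23\,\mathbf 1_{|z|<1}.\tag{7.3}$$

Take $\varphi$ compactly supported in $\big(\mathbb R\times(0,\infty)\big)\cup\big((-1,1)\times\{0\}\big)$, with $\varphi(z,0)=0$. On its support $u_z\gtrsim\nu^{1/4}$, by (4.1) and (4.3), and so $\mathcal R[\varphi]=O(\sqrt\nu)$. We stress that the support may cross the lines $z=\pm1$, which correspond to the stagnation points.

Any weak-$*$ limit $\zeta_b$ of $\zeta$ is therefore a bounded weak solution of
$$\partial_z\zeta_b=a(z)\,\partial_Y^2\zeta_b\ \text{ in }\mathbb R\times(0,\infty),\qquad\zeta_b(z,0)=3\ \text{ for }|z|<1.$$
For $z<-1$, $\zeta_b$ does not depend on $z$, and it is $O(e^z)$ by (5.1). So it vanishes there. By uniqueness of bounded solutions of the heat equation on a half-line, for $z>-1$,
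$$\zeta_b=3\operatorname{erfc}\Big(\frac Y{2\sqrt{\tau(z)}}\Big),\qquad\tau(z)=\int_{-1}^za .\tag{7.4}$$
Explicitly, $\tau=\frac12(1+z)^2(2-z)$ on $[-1,1]$. For $z\ge1$ we have $\tau=2$, and $\zeta_b$ equals
$$\zeta_1(Y):=3\operatorname{erfc}\Big(\frac Y{2\sqrt2}\Big).$$

### 7.2 The wake

Set $Z=\sqrt\nu\,z$. We use in (7.2) the test function $\chi_1(z)\varphi(Z,Y)$. Here $\varphi\in C_c^\infty([0,\infty)\times(0,\infty))$, and $\chi_1$ is smooth, equal to $0$ for $z\le2$ and to $1$ for $z\ge3$.

On the support, $r^2\simeq\sqrt\nu$ and $u_z\simeq1$. The integral of $\mathcal R$ is thus $O(\sqrt\nu)$. For $Z>0$ we have, boundedly on the support,
$$\frac{a_\nu}{\sqrt\nu}=\frac{Y|u|^2}{\Psi u_z}\to2Y,\qquad\frac{r^2}{\sqrt\nu\,u_z}\to2Y.\tag{7.5}$$
By Section 7.1, the term containing $\chi_1'$ tends to $\int\zeta_1\,\varphi(0,Y)\,dY$. Any weak-$*$ limit $\zeta_w$ of $\zeta$ in the variables $(Z,Y)$ is therefore a bounded weak solution of
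$$\partial_Z\zeta_w=\partial_Y^2(2Y\zeta_w)\ \text{ for }Z,Y>0,\qquad\zeta_w(0,\cdot)=\zeta_1.\tag{7.6}$$

In the variable $\sqrt{2Y}$, this is the radial heat equation in $\mathbb R^4\setminus\{0\}$. The origin is removable for bounded solutions. Hence $\zeta_w$ is the heat flow of $\zeta_1$ in $\mathbb R^4$.

The function $\beta(Z,Y)=\int_Y^\infty\zeta_w$ solves $\partial_Z\beta=2\partial_Y(Y\partial_Y\beta)$. The Gaussian bounds on $\zeta_w$ give $\int\beta^2\,dY\to0$ as $Z\to\infty$. The energy identity for $\beta$ then reads
$$4\int_0^\infty\!\!\int_0^\infty Y\zeta_w^2\,dY\,dZ=\int_0^\infty\beta(0,Y)^2\,dY.\tag{7.7}$$

### 7.3 Strong convergence

Since $J$ is quadratic in $\zeta$, we need the following.

**Lemma 7.1.** *The convergence $\zeta\to\zeta_b$ is strong in $L^2_{loc}((-1,1)\times(0,\infty))$. The convergence $\zeta\to\zeta_w$ is strong in $L^2_{loc}((0,\infty)^2)$.*

*Proof.* Set $t=\ell z$, with $\ell=1$ in the first case and $\ell=\sqrt\nu$ in the second. On a compact rectangle of the $(t,Y)$ domain,
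$$r^2\simeq\ell,\qquad u_z\simeq1,\qquad dx=\frac{2\pi\sqrt\nu}{\ell u_z}\,dY\,dt .$$
Below, norms are those of $L^2(dY\,dt)$ on such rectangles, and $\nabla$ is the gradient in $x$.

We test the identity $L(\zeta^2)=-2\nu|\nabla\zeta|^2$ with a fixed cut-off $\varphi(t,Y)\ge0$. Since $|u\cdot\nabla\varphi+\nu E^2\varphi|\lesssim\ell$, we get
$$\nu\|\nabla\zeta\|^2\lesssim\ell .$$
As $\partial_r\zeta=ru_z\,\partial_Y\zeta/\sqrt\nu$, it follows that $\|\partial_Y\zeta\|\lesssim1$.

Next we test $L\zeta=0$ with an arbitrary $\varphi$ supported in the rectangle, and integrate by parts once:
$$\Big|\iint\zeta\,\varphi_t\,dY\,dt\Big|\lesssim\frac\nu\ell\iint|\nabla\zeta|\Big(|\nabla\varphi|+\frac{|\varphi|}r\Big)dY\,dt\lesssim\|\varphi_Y\|+\|\varphi\|+\sqrt\nu\,\|\varphi_t\|.$$
Hence there are functions $k_\nu\to0$ in $L^2$ such that $\partial_t(\zeta+k_\nu)$ is bounded in $L^2_tH^{-1}_Y$.

After a fixed mollification in $Y$, $\zeta+k_\nu$ is locally bounded in $H^1$, hence compact in $L^2_{loc}$. The bound on $\partial_Y\zeta$ makes the mollification error of $\zeta$ uniformly small. The lemma follows. ∎

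### 7.4 Conclusion

We split the integral $J$ at $z=2$. We use the classical values
$$\int_0^\infty\operatorname{erfc}=\frac1{\sqrt\pi},\qquad\int_0^\infty\operatorname{erfc}^2=\frac{2-\sqrt2}{\sqrt\pi},\qquad\int_0^\infty\Big(\int_y^\infty\operatorname{erfc}\Big)^2dy=\frac{\sqrt2-1}{3\sqrt\pi}.$$

For $z\le2$, the integrand is $O(e^z(1+Y)^{-39})$, by (4.3) and (5.1). For $|z|<1$, the factor $1-2\Psi^h$ tends to $1$. By (7.3), (7.4) and Lemma 7.1, this part of $J$ converges to
$$\frac{4\pi}3\int_{-1}^1\!\int_0^\infty(\zeta_b^2-6\zeta_b)\,dY\,dz=-24\sqrt\pi\int_{-1}^1(1+z)\sqrt{2-z}\,dz=-\frac{96\sqrt\pi}5\,(3\sqrt3-2).$$

For $z\ge2$ we have $r^2/u_z\lesssim\sqrt\nu\,Y$. As in (6.4), the term that is linear in $\zeta$ contributes $O(\sqrt\nu)$. In the variables $(Z,Y)$, the quadratic term is dominated by the integrable function
$$CY(1+Z)^{-16/5}\Big(1+\frac Y{1+Z}\Big)^{-80}.$$
By (7.5), (7.7) and Lemma 7.1, this part of $J$ converges to
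$$4\pi\iint Y\zeta_w^2\,dY\,dZ=\pi\int_0^\infty\Big(\int_Y^\infty\zeta_1\Big)^2dY=48\sqrt\pi\,(2-\sqrt2).$$

Adding the two contributions,
$$J\to-\frac{48\sqrt\pi}5\big(6\sqrt3+5\sqrt2-14\big)=-12\pi\,\frac{c_M}{\sqrt2}.$$
We insert this in (7.1) and recall that $\nu=2/\mathrm{Re}$ and $C_D=2\mathcal F/\pi$. This proves Theorem 2.3. ∎
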